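\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\ls}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\J}{\mathcal{J}}

\title[Landau damping on the real line]{Nonlinear Landau damping on the real line for the Hartree and Vlasov equations}
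\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Penrose-stable homogeneous equilibria of infinitely many particles on the real line. The interaction is an even finite measure, possibly a delta function. First, for the nonlinear Hartree equation, we show that the density of a small perturbation of finite regularity decays at the free rate $t^{-1}$ (Theorem \ref{thm:A}). Next, for analytic data, we prove decay bounds which are uniform in $\hbar\in[0,1]$, and a semi-classical limit valid for all times (Theorem \ref{thm:B}). The case $\hbar=0$ is nonlinear Landau damping on $\R$ for the screened Vlasov--Poisson and Vlasov--Benney equations. In both settings the rate is optimal, and the perturbation scatters after a logarithmic correction (Corollary \ref{cor:C}). The main tool at finite regularity is a borderline, frequency-localized version of the wave operator bounds of Hadama and Hong (Proposition \ref{prop:wave}).
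\end{abstract}

\maketitle

\section{Introduction}

A homogeneous gas is a stationary state of the Hartree equation in quantum mechanics, and of the Vlasov equation in classical mechanics. If it is linearly stable, one expects the density created by a small localized disturbance to die out. For short-range interactions on $\R^d$, this has been proved for both models when $d\geq2$. The aim of this paper is to prove it in the remaining dimension $d=1$.

\subsection{Nonlinear Hartree equation at positive density}
We study the equation
\begin{equation}\label{eq:NLH}
i\hbar\pl_t\gamma=\Big[-\frac{\hbar^2}{2}\pl_x^2+w*\rho_\gamma,\gamma\Big],\qquad \rho_\gamma(x):=2\pi\hbar\,\gamma(x,x),
\end{equation}
for a self-adjoint operator $\gamma(t)$ on $L^2(\R)$. Let $p=-i\hbar\pl_x$. A Fourier multiplier $g(p)$ has constant density, and so it is a stationary solution. We look for solutions $\gamma=g(p)+Q$ with $Q$ small. When $w$ is a multiple of the delta function, \eqref{eq:NLH} is the cubic Schr\"odinger equation for mixed states. In the theory of ocean waves it is known as the Alber equation \cite{Alber}.

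The analysis of \eqref{eq:NLH} near $g(p)$ was initiated by Lewin and Sabin, who proved global well-posedness \cite{LS1} and, in two dimensions, asymptotic stability \cite{LS2}. The latter result was extended to higher dimensions, to rougher interactions and to larger classes of data in \cite{CHP,CdS,Hadama,BHS}. Pointwise decay of the density is due to You \cite{You}, and the exchange term is included by Nguyen and You \cite{NY}. In three dimensions, Smith \cite{Smith1,Smith2} obtained estimates uniform in $\hbar$ and a semi-classical limit uniform in time. These asymptotic stability results concern $d\geq2$. For $d=1$, damping for the \emph{linearized} Alber equation is proved in \cite{AAPS}. To our knowledge, the nonlinear problem has remained open.

\subsection{Vlasov equation}
A perturbation $g(v)+f(t,x,v)$ of a classical equilibrium obeys
\begin{equation}\label{eq:Vlasov}
\pl_tf+v\pl_xf-\pl_xV\,\pl_v(g+f)=0,\qquad V=w*\rho,\qquad\rho=\int_\R f\,dv.
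\end{equation}
For $w=\frac12e^{-|x|}$ this is the screened Vlasov--Poisson equation, and for the delta function it is the Vlasov--Benney equation.

On the torus, nonlinear Landau damping was proved by Mouhot and Villani \cite{MV}; see also \cite{GNR}. There, high regularity is needed because of resonances called plasma echoes \cite{Bedrossian}. For screened interactions on $\R^d$, damping was proved for $d\geq3$ by Bedrossian, Masmoudi and Mouhot \cite{BMM} and by Han-Kwan, Nguyen and Rousset \cite{HNR}, and for $d=2$ by Huang, Nguyen and Xu \cite{HNX}. On the line, the results we know of concern the vacuum $g=0$. Iacobelli, Rossi and Widmayer \cite{IRW} proved long-time stability for analytic data, and Wei \cite{Wei} proved global decay for Gevrey-2 data.

\subsection{Wave operators in one dimension}
Our starting point is the work of Hadama and Hong \cite{HH} on the three-dimensional Hartree equation near vacuum. They factor the solution into the free flow and a unitary wave operator, and they bound the wave operator in weighted spaces by commuting it with the vector field $\J_t=x+it\hbar\nabla$. The potential is then never treated as a perturbation. It enters only through quantities such as
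\begin{equation}\label{eq:HHcond}
\int t\,\|\nabla V(t)\|_{L^\infty}\,dt.
\end{equation}
See \cite{HadamaLR} for long-range interactions near vacuum.

Two difficulties appear on the line. First, $\|\pl_xV(t)\|_{L^\infty}$ is of size $t^{-2}$, so \eqref{eq:HHcond} diverges and weighted norms of the solution may grow. Second, all frequencies are collinear, so the mechanism which suppresses echoes in \cite{BMM} is absent. The two difficulties interact, because the strength of an echo is measured by one of the growing norms.

We show that the method of \cite{HH} still gives enough. At spatial frequencies below $\kappa$, it limits the growth to the factor $1+\kappa\log t$. With this bound, all the echoes together cost at most one derivative.

\subsection{Basic notations}
We write $\jb a=1+|a|$ for $a\in\R$, and $\jb z=1+|k|+|\eta|$ for $z=(k,\eta)\in\R^2$. The Fourier transforms are $\wh u(k)=\int e^{-ikx}u\,dx$ and $\wh f(k,y)=\iint e^{-ikx-iyv}f\,dxdv$. The equations are autonomous, and it is convenient to prescribe the initial data $f_\ini$ at time $t=1$.

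\subsubsection{Wigner transform}
For $\hbar>0$, we identify $Q$ with its Wigner transform
$$f(x,v)=\int_\R Q\Big(x+\frac y2,x-\frac y2\Big)e^{-iyv/\hbar}dy.$$
Then $\rho_Q=\int f\,dv$ and $\|f\|_{L^2}^2=2\pi\hbar\|Q\|_{\mathfrak S^2}^2$, where $\mathfrak S^2$ is the Hilbert--Schmidt class. Moreover, $f$ is real if and only if $Q$ is self-adjoint. The Fourier transform of $f$ in $v$ is $2\pi\hbar\,Q(x-\frac{\hbar y}2,x+\frac{\hbar y}2)$. In this representation, $\frac1{i\hbar}[V,\cdot\,]$ is the multiplication by
\begin{equation}\label{eq:mult}
\frac i\hbar\Big\{V\Big(x+\frac{\hbar y}2\Big)-V\Big(x-\frac{\hbar y}2\Big)\Big\}.
\end{equation}
At $\hbar=0$ this becomes $iy\,\pl_xV(x)$, which represents $\pl_xV\pl_v$.

\subsubsection{Profile}
Let
$$\phi(t,k,\eta):=\wh f(t,k,\eta-kt),\qquad \phi_\ini:=\phi(1),$$
and set $S(a)=\frac2\hbar\sin\frac{\hbar a}2$ for $\hbar>0$ and $S(a)=a$ for $\hbar=0$. Thus $|S(a)|\leq\min(|a|,2/\hbar)$. By \eqref{eq:mult}, both \eqref{eq:NLH} and \eqref{eq:Vlasov} (the case $\hbar=0$) take the form
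\begin{equation}\label{eq:profile}
\pl_t\phi=F(t)+B(t)\phi,
\end{equation}
where
\begin{align*}
F(t,z)&:=-S\big(k(\eta-kt)\big)\,\wh g(\eta-kt)\,\wh V(t,k),\\
(B(t)\psi)(z)&:=-\frac1{2\pi}\int_\R S\big(l(\eta-kt)\big)\,\wh V(t,l)\,\psi(k-l,\eta-lt)\,dl,
\end{align*}
and
\begin{equation}\label{eq:self}
\wh V(t,k)=\wh w(k)\wh\rho(t,k),\qquad\wh\rho(t,k)=\phi(t,k,kt).
\end{equation}
By a \emph{solution} we mean a real $f\in C_tL^2(\R^2)$ such that $\phi$ is continuous in $(t,z)$, $\jb k^4\wh\rho$ is bounded on bounded time intervals, and \eqref{eq:profile}--\eqref{eq:self} hold in $L^2_{\rm loc}$ after integration in time.

\subsubsection{Linear propagators and vector field}
For $\hbar>0$, let $\CU(t)=e^{it\hbar\pl_x^2/2}$, let $\CU_V(t,s)$ be the propagator of $i\hbar\pl_tu=(\frac12p^2+V(t))u$, and let $\J_t=x-tp$. Up to a constant factor, multiplying $\phi$ by $\eta$ amounts to replacing $Q$ by $[\J_t,Q]$.

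\section{Main results}

Throughout the paper, $w$ is a real, even, finite measure on $\R$, and $g$ is a real Schwartz function. For $k\neq0$ and $u\geq0$, we set
$$\CK_k(u):=\wh w(k)\,\frac{S(|k|u)}{|k|}\,\wh g(u\operatorname{sgn}k).$$
Linear stability is expressed by the usual Penrose condition: for some $c_0>0$,
\begin{equation}\label{eq:Penrose}
\Big|1+\int_0^\infty e^{-\xi u}\CK_k(u)\,du\Big|\geq c_0\qquad\text{for all }k\neq0\text{ and }\operatorname{Re}\xi\geq0.
\end{equation}

\begin{remark}
$(i)$ Condition \eqref{eq:Penrose} holds uniformly in $\hbar$ if $\|\wh w\|_{L^\infty}\int_0^\infty u|\wh g(u)|du<1$, whatever the sign of $w$.\\
$(ii)$ If $\wh w\geq0$, it holds uniformly in $\hbar$, with no size restriction, for the Maxwellian and for the Fermi--Dirac distribution at positive temperature (Lemma \ref{lem:examples}).\\
$(iii)$ The unscreened Coulomb interaction and the Fermi sea at zero temperature are not covered.
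\end{remark}

\subsection{Landau damping for the nonlinear Hartree equation}
Our first result holds for fixed $\hbar>0$, which we normalize to $1$.

\begin{theorem}[Damping at finite regularity]\label{thm:A}
Let $\hbar=1$ and $\sigma>6$, and assume \eqref{eq:Penrose}. There exist $\ep_0,C>0$ with the following property. Let $f_\ini$ be real, with $\wh f_\ini$ continuous and
\begin{equation}\label{eq:dataA}
|\wh f_\ini(z)|\leq\ep\jb z^{-\sigma},\qquad\ep\leq\ep_0.
\end{equation}
Then \eqref{eq:NLH} has a unique solution on $[1,\infty)$ such that $\jb z^\sigma\phi$ is bounded on bounded time intervals, and
\begin{equation}\label{eq:decayA}
|\wh\rho(t,k)|\leq C\ep\jb{kt}^{1-\sigma}.
\end{equation}
In particular, $\|\pl_x^j\rho(t)\|_{L^\infty}\ls\ep\,t^{-1-j}$ for all integers $0\leq j<\sigma-2$.
\end{theorem}

\begin{remark}
$(i)$ We have $\wh f_\ini(k,y)=2\pi\operatorname{Tr}(e^{-i(kx+yp)}Q_\ini)$. Hence \eqref{eq:dataA} holds with $\sigma=7$ if $Q_\ini$ and its iterated commutators with $x$ and $p$, up to order seven, are small in the trace norm. We have not tried to minimize $\sigma$.\\
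$(ii)$ Taking for $w$ a multiple of the delta function, of either sign, we obtain nonlinear Landau damping for the Alber equation.
\end{remark}

\subsection{Uniform bounds and Landau damping for the Vlasov equation}
The proof of Theorem \ref{thm:A} uses $|S|\leq2/\hbar$, so it degenerates as $\hbar\to0$. For analytic data, our second result removes the dependence on $\hbar$.

\begin{theorem}[Uniform damping and semi-classical limit]\label{thm:B}
Let $c_0,\lambda_0>0$, and assume that $|\wh g(y)|\ls e^{-\lambda_0|y|}$. There exist $\ep_0,c,C>0$, independent of $\hbar$, such that the following hold whenever $f_\ini\in\mathcal S(\R^2)$ is real and
$$|\wh f_\ini(k,y)|\leq\ep\,e^{-\lambda_0(|k|+|y|)},\qquad\ep\leq\ep_0.$$
\begin{enumerate}
\item[$(i)$] For each $\hbar\in[0,1]$ satisfying \eqref{eq:Penrose}, there is a solution on $[1,\infty)$ with data $f_\ini$ whose density obeys
$$|\wh{\rho^\hbar}(t,k)|\leq C\ep\,e^{-c|kt|}.$$
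For $\hbar=0$, it is a classical solution of \eqref{eq:Vlasov}.
\item[$(ii)$] If \eqref{eq:Penrose} holds both at $\hbar$ and at $0$, then
$$|\wh{\rho^\hbar}(t,k)-\wh{\rho^0}(t,k)|\leq C\ep\hbar^2e^{-c|kt|}\qquad\text{for all }t\geq1.$$
\end{enumerate}
\end{theorem}

\begin{remark}
No decay of $\wh w$ is required, so the Vlasov--Benney equation is included. We do not claim that analyticity is necessary. For $g=0$ and the screened interaction, Wei \cite{Wei} needs less.
\end{remark}

\subsection{Asymptotic profile and modified scattering}
The long-range effect of the potential is described by the phase
$$\Theta(t,v):=\int_1^tV(s,sv)\,ds.$$

\begin{corollary}[Long-time asymptotics]\label{cor:C}
The solutions in Theorems \ref{thm:A} and \ref{thm:B} have the following properties as $t\to\infty$.
\begin{enumerate}
\item[$(i)$] There is a continuous function $a$, vanishing at infinity, such that uniformly in $v$,
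$$t\rho(t,tv)\to a(v)\qquad\text{and}\qquad\frac{\Theta(t,v)}{\log t}\to\wh w(0)a(v).$$
If $\wh f_\ini(0,0)\neq0$, then $a\not\equiv0$, so the decay rate $t^{-1}$ is optimal.
\item[$(ii)$] If $\hbar>0$, then $e^{i\Theta(t,p)/\hbar}\,\CU(t)^*Q(t)\,\CU(t)\,e^{-i\Theta(t,p)/\hbar}$ converges in $\mathfrak S^2$.
\item[$(iii)$] If $\hbar=0$, then $f(t,x+tv+\pl_v\Theta(t,v),v)$ converges in $L^2(\R^2)$.
\end{enumerate}
\end{corollary}

\subsection{Organization of this paper}
Section \ref{sec:linear} contains the linear estimates, including the key bound for the wave operator. Theorem \ref{thm:A} is proved in Section \ref{sec:A} by a bootstrap argument, and Theorem \ref{thm:B} in Section \ref{sec:B} by expanding the wave operator. Corollary \ref{cor:C} is proved in Section \ref{sec:C}.

\section{Key estimates for linear flows}\label{sec:linear}

\subsection{Linear response of the equilibrium}
If $\wh V=\wh w\,r$, then $\int_1^tF(s,k,kt)\,ds=-(\CL r)(t,k)$, where
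$$(\CL r)(t,k):=\int_1^t|k|\,\CK_k\big(|k|(t-s)\big)\,r(s,k)\,ds$$
and $(\CL r)(t,0):=0$. This is a Volterra operator whose kernel is continuous in $(t,s,k)$, so $1+\CL$ is invertible on continuous functions. For a solution, we obtain
\begin{equation}\label{eq:Volterra}
(1+\CL)\wh\rho(t,k)=\psi(t,k,kt),\qquad\text{where}\quad\psi(t):=\phi(t)-\int_1^tF(s)\,ds.
\end{equation}
The next lemma is standard (compare \cite{GNR}). We prove it to keep track of the uniformity.

\begin{lemma}[Resolvent kernel]\label{lem:resolvent}
Assume \eqref{eq:Penrose}. For $k\neq0$,
\begin{equation}\label{eq:resolvent}
(1+\CL)^{-1}h(t,k)=h(t,k)-\int_1^t|k|\,\CR_k\big(|k|(t-s)\big)\,h(s,k)\,ds,
\end{equation}
where $\int_0^\infty\jb u^M|\CR_k(u)|du\leq C_M$ for every $M$. If $|\wh g(y)|\ls e^{-\lambda_0|y|}$, then $\int_0^\infty e^{\lambda_1u}|\CR_k(u)|du\leq C$ for some $\lambda_1>0$. The constants do not depend on $k$ or $\hbar$. Finally, $\CR_k$ has limits in $L^2(0,\infty)$ as $k\to0^\pm$.
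\end{lemma}

\begin{proof}
We have $|\CK_k(u)|\leq\|\wh w\|_{L^\infty}u|\wh g(u)|$. Hence the Laplace transform $\widetilde\CK_k$ and each of its derivatives are bounded, uniformly in $k$ and $\hbar$, in the Hardy spaces $H^2$ and $H^\infty$ of the right half-plane. By \eqref{eq:Penrose}, the function $\widetilde\CK_k/(1+\widetilde\CK_k)$ and each of its derivatives are uniformly bounded in $H^2$. By the Paley--Wiener theorem, this function is the Laplace transform of some $\CR_k$ with $\jb u^{M+1}\CR_k$ uniformly bounded in $L^2(0,\infty)$. The identity $\CR_k+\CK_k*\CR_k=\CK_k$ gives \eqref{eq:resolvent}, and the Cauchy--Schwarz inequality gives the weighted $L^1$ bound.

In the analytic case, $\widetilde\CK_k'$ is uniformly bounded for $\operatorname{Re}\xi\geq-\lambda_0/2$. So $|1+\widetilde\CK_k|\geq c_0/2$ for $\operatorname{Re}\xi\geq-2\lambda_1$ if $\lambda_1$ is small. The same argument in this half-plane bounds $e^{2\lambda_1u}\CR_k$ in $L^2$.

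Lastly, $\|\CR_k-\CR_{k'}\|_{L^2}\leq c_0^{-2}\|\CK_k-\CK_{k'}\|_{L^2}$ by Plancherel's theorem, and $\CK_k\to\wh w(0)u\,\wh g(\pm u)$ in $L^2$ as $k\to0^\pm$.
\end{proof}

\begin{lemma}[Stable equilibria]\label{lem:examples}
If $\wh w\geq0$, $g$ is even and $g'<0$ on $(0,\infty)$, then \eqref{eq:Penrose} holds with $c_0$ independent of $\hbar\geq0$.
\end{lemma}

\begin{proof}
This is Penrose's classical argument. Let $\beta=\hbar|k|/2$, and let $g_\beta(v)$ be the average of $g$ over $[v-\beta,v+\beta]$, with $g_0=g$. Then $g_\beta$ is even, $g_\beta'<0$ on $(0,\infty)$, and $\widetilde\CK_k=\wh w(k)m_\beta$, where
$$m_\beta(\xi)=\int_0^\infty e^{-\xi u}u\,\wh{g_\beta}(u)\,du=\int_\R\frac{-vg_\beta'(v)}{\xi^2+v^2}\,dv\qquad(\operatorname{Re}\xi>0).$$
The last expression is never a negative number, and $m_\beta(0)\geq0$ by continuity. For real $b\neq0$, we have $|\operatorname{Im}m_\beta(ib)|=\pi|g_\beta'(b)|\neq0$. Thus $1+\theta m_\beta(\xi)\neq0$ for $0\leq\theta\leq\|\wh w\|_{L^\infty}$ and $\operatorname{Re}\xi\geq0$. Since $u\,\wh{g_\beta}(u)=\beta^{-1}\sin(\beta u)\wh g(u)$, the function $m_\beta(\xi)$ is jointly continuous and tends to zero as $\beta+|\xi|\to\infty$. The lemma follows by compactness.
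\end{proof}

\subsection{Wave operators}
In this subsection, $V$ is a given real potential with $\wh V$ continuous and $|\wh V(t,l)|\leq\delta\jb{lt}^{-4}$. Let $\CW(t)$ be the propagator of $\pl_t\phi=B(t)\phi$ with $\CW(1)=1$. This is the finite-time wave operator, acting on profiles, and it is unitary on $L^2(\R^2)$. Indeed, for $\hbar>0$ the operator $B(t)$ is bounded and skew-adjoint by \eqref{eq:mult}. For $\hbar=0$, $\CW(t)$ is induced by the area-preserving characteristic flow.

The linear equation \eqref{eq:profile} is solved by
\begin{equation}\label{eq:Duhamel}
\phi(t)=\CW(t)\Big\{\phi_\ini+\int_1^t\CW(s)^{-1}F(s)\,ds\Big\}.
\end{equation}
With $y=\eta-kt$, we have $\jb\eta|F|\leq\delta|k|\jb{kt}^{-3}\jb y^2|\wh g(y)|$. Hence
\begin{equation}\label{eq:source}
\|\jb\eta F(t)\|_{L^2}\ls\delta\,t^{-3/2}.
\end{equation}

The following is our substitute for the weighted wave operator bounds of \cite{HH}.

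\begin{proposition}[Localized weighted bounds]\label{prop:wave}
Let $\hbar=1$, $\sigma>6$ and $\delta\leq1$. Let $\phi$ be a continuous solution of \eqref{eq:profile} on $[1,T]$, and suppose that
\begin{equation}\label{eq:rough}
|\wh V(t,l)|\leq\delta\jb{lt}^{1-\sigma},\qquad|\phi(t,z)|\leq\delta\jb z^{1-\sigma}\jb{kt}.
\end{equation}
Given $1\leq\tau\leq\tau'\leq\min(2\tau,T)$ and $K\geq1/\tau$, set
$$\kappa=\min(K,1),\qquad\Lambda=1+\kappa\log\tau,\qquad\phi^*(z)=\sup_{\tau\leq t\leq\tau'}|\phi(t,z)|.$$
Then
\begin{equation}\label{eq:wave}
\iint_{|k|\leq K}\Big(\Lambda+\frac{\eta^2}\Lambda\Big)\phi^*(k,\eta)^2\,dkd\eta\ls\delta^2\kappa\Lambda,
\end{equation}
with a constant depending only on $g$ and $\sigma$.
\end{proposition}

\begin{proof}
Let $\chi(k)=\jb{k/\kappa}^{-1}$ if $\kappa<1$, and $\chi\equiv1$ if $\kappa=1$. In both cases,
\begin{equation}\label{eq:chi}
\chi\geq\tfrac12\ \text{ on }[-K,K],\qquad\min(|k|,1)\chi(k)\leq\kappa.
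\end{equation}
We use the weights $m_0=\chi^2$ and $m_1=\chi^3\jb\eta$ for times $t\geq t_0:=1/\kappa$. Note that $1\leq t_0\leq\tau$. By \eqref{eq:rough} and \eqref{eq:source},
$$\|m_j\phi(t_0)\|_{L^2}+\int_{t_0}^T\|m_jF(t)\|_{L^2}\,dt\ls\delta\kappa^{1/2},\qquad j=0,1.$$
Since $\pl_t(m_j\phi)=B(m_j\phi)+[m_j,B]\phi+m_jF$, the unitarity of $\CW$ gives
\begin{equation}\label{eq:energy}
\|m_j\phi(t)\|_{L^2}\leq C\delta\kappa^{1/2}+\int_{t_0}^t\|[m_j,B(s)]\phi(s)\|_{L^2}\,ds.
\end{equation}

Write $z'=(k',\eta')=(k-l,\eta-ls)$. The commutator is obtained by inserting $m_j(z)-m_j(z')$ in the integral defining $B(s)$. For $\kappa s\geq1$ and $n=2,3$, we have
$$|\chi(k)^n-\chi(k')^n|\leq\big(\jb{l/\kappa}^n-1\big)\chi(k')^n\leq\frac n{\kappa s}\jb{ls}^n\chi(k')^n.$$
Since $\eta-ks=\eta'-k's$, the factor $S=S(l(\eta-ks))$ satisfies both $|S|\leq2$ and
$$|S|\leq2\jb{ls}\Big(\frac{|\eta'|}s+\min(|k'|,1)\Big).$$
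We use the first bound when the difference falls on $\chi$. We use the second, together with $|\jb\eta-\jb{\eta'}|\leq|ls|$ and \eqref{eq:chi}, when it falls on $\jb\eta$. This gives
\begin{align*}
|S|\,|m_0(z)-m_0(z')|&\ls\jb{ls}^2\,\frac{m_0(z')}{\kappa s},\\
|S|\,|m_1(z)-m_1(z')|&\ls\jb{ls}^4\Big(\frac{m_1(z')}{\kappa s}+\kappa\,m_0(z')\Big).
\end{align*}
As $\sigma>6$, we have $\int\jb{ls}^4|\wh V(s,l)|dl\ls1/s$. By Minkowski's inequality,
$$\|[m_0,B]\phi\|_{L^2}\ls\frac{\|m_0\phi\|_{L^2}}{\kappa s^2},\qquad\|[m_1,B]\phi\|_{L^2}\ls\frac{\|m_1\phi\|_{L^2}}{\kappa s^2}+\frac\kappa s\|m_0\phi\|_{L^2}.$$
Because $\int_{t_0}^\infty(\kappa s^2)^{-1}ds=1$, Gr\"onwall's inequality in \eqref{eq:energy} yields
\begin{equation}\label{eq:m01}
\|m_0\phi(t)\|_{L^2}\ls\delta\kappa^{1/2},\qquad\|m_1\phi(t)\|_{L^2}\ls\delta\kappa^{1/2}(1+\kappa\log t).
\end{equation}

To pass to $\phi^*$, we use $\phi^*\leq|\phi(\tau)|+\int_\tau^{\tau'}(|B\phi|+|F|)ds$. From $m_j(z)\leq\jb{ls}^4m_j(z')$ and $|S|\leq2$, we get $\|m_jB\phi\|_{L^2}\ls s^{-1}\|m_j\phi\|_{L^2}$. Hence \eqref{eq:m01} implies $\|m_j\phi^*\|_{L^2}\ls\delta\kappa^{1/2}\Lambda^j$ for $j=0,1$. By \eqref{eq:chi}, this proves \eqref{eq:wave}.
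\end{proof}

\section{Damping for the nonlinear Hartree equation: Proof of Theorem \ref{thm:A}}\label{sec:A}

In this section, $\hbar=1$ and $\sigma>6$.

\subsection{Local well-posedness}
Let $\|\psi\|_\sigma=\sup_z\jb z^\sigma|\psi(z)|$, so that $\|\phi_\ini\|_\sigma\leq2^\sigma\ep$. If $V$ is given by \eqref{eq:self}, then
$$\|F(t)\|_\sigma\ls\|\phi(t)\|_\sigma,\qquad\|B(t)\psi\|_\sigma\ls\|\phi(t)\|_\sigma\|\psi\|_\sigma.$$
Indeed, this follows from $|S|\leq2$, from $\jb z\leq\jb{(k,kt)}\jb{\eta-kt}$, and from
$$\int_\R\jb{(l,lt)}^{-\sigma}\jb{z-(l,lt)}^{-\sigma}dl\ls\jb z^{-\sigma}.$$
Both $F$ and $B$ are linear in $\phi$, and the equation preserves the reality condition $\phi(t,-z)=\overline{\phi(t,z)}$. So the contraction principle, applied to continuous functions of $(t,z)$, gives a unique maximal solution. It is locally Lipschitz in $t$ for $\|\cdot\|_\sigma$, and it continues as long as $\|\phi(t)\|_\sigma$ stays bounded.

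\subsection{A time-dependent weight}
As in the work of Bedrossian and Masmoudi \cite{BM}, we let each frequency grow during the times when it is resonant. For $s,t,N\geq1$, define
$$\mu(s,N):=\min\Big(1,\frac{N^2}s\Big)+\min\Big(\frac Ns,\frac sN\Big)\log N,\qquad E(t,N):=\exp\Big(\frac14\int_1^t\mu(s,N)\frac{ds}s\Big).$$
We shall compare $|\phi|$ with
$$b(t,z):=\jb z^{-\sigma}\Big(1+\frac{|k|t}{\jb z}\Big)E(t,\jb z).$$

\begin{lemma}[Properties of the weight]\label{lem:weight}\
\begin{enumerate}
\item[$(i)$] $1\leq E(t,N)\leq2N$.
\item[$(ii)$] $E(t,N')\ls\jb{N-N'}^2E(t,N)$. If $|N-N'|\leq\frac12\sqrt N$, then $E(t,N')\ls E(t,N)$.
\item[$(iii)$] $b(s,k,\eta')\ls\jb{\eta-\eta'}^{\sigma+3}\,b(t,k,\eta)$ for $s\leq t$.
\item[$(iv)$] With $N=\jb z$ and $\omega(s):=\min(1,N|k|+N^2/s)$, we have $s^{-1}\omega(s)\,b(s,z)\ls\pl_sb(s,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\int_1^\infty\min(1,N^2/s)\frac{ds}s=1+2\log N$ and $\int_1^\infty\min(N/s,s/N)\frac{ds}s\leq2$, which proves $(i)$. Differentiating under the integral sign, we also get $|\pl_N\log E|\leq(1+\log N)/N$.

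Let $N_*=\max(N,N')$. If $|N-N'|\leq\frac12\sqrt{N_*}$, it follows that
$$|\log E(t,N')-\log E(t,N)|\leq(1+\log N_*)N_*^{-1/2}\ls1.$$
Otherwise, $E(t,N')\leq2N_*\leq8|N-N'|^2$ by $(i)$. This proves $(ii)$. Part $(iii)$ follows, because $b$ increases in time and $\jb{(k,\eta)}\leq\jb{\eta-\eta'}\jb{(k,\eta')}$.

For $(iv)$, we compute
$$\pl_s\log b=\frac{|k|}{N+|k|s}+\frac{\mu(s,N)}{4s}.$$
If $|k|s\geq N$, the first term is at least $1/(2s)$. Otherwise $N|k|\leq N^2/s$, and so $\omega\leq2\mu$.
\end{proof}

\subsection{Estimate of the nonlinear term}

\begin{proposition}\label{prop:nonlinear}
Let $\phi$ be a solution on $[1,T]$ with $|\phi|\leq\delta b$, where $\delta$ is sufficiently small. Then, for $t\leq T$,
$$\int_1^t|(B(s)\phi(s))(z)|\,ds\ls\delta^2b(t,z),$$
with a constant independent of $T$.
\end{proposition}

\begin{proof}
By \eqref{eq:self}, we have
\begin{equation}\label{eq:Vsharp}
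|\wh V(s,l)|\ls\delta\jb{(l,ls)}^{-\sigma}E\big(s,\jb{(l,ls)}\big).
\end{equation}
Thus, by Lemma \ref{lem:weight} $(i)$, the bounds \eqref{eq:rough} hold with $C\delta$ in place of $\delta$. Fix $z=(k,\eta)$, and put
$$N=\jb z,\qquad P(s)=1+\frac{|k|s}N,\qquad z'=(k',\eta')=(k-l,\eta-ls).$$
We must estimate the integral, over $1\leq s\leq t$ and $l\in\R$, of
$$G(s,l):=\big|S\big(l(\eta-ks)\big)\big|\,|\wh V(s,l)|\,|\phi(s,z')|.$$

\noindent\textbf{(Case 1. $\jb{z'}\geq N/4$)}
Here $1+|k'|s/\jb{z'}\leq4\jb{ls}P(s)$ and $|\jb{z'}-N|\leq2|ls|$. So $b(s,z')\ls\jb{ls}^3b(s,z)$ by Lemma \ref{lem:weight} $(ii)$. Also $|S|\leq2\jb{ls}\omega(s)$. Therefore, on this region,
$$\int G\,dl\ls\delta^2\omega(s)b(s,z)\int_\R\jb{ls}^{5-\sigma}dl\ls\delta^2\pl_sb(s,z)$$
by Lemma \ref{lem:weight} $(iv)$. Integration in $s$ gives the required bound.

In the remaining cases $\jb{z'}<N/4$. Since $|\jb{(l,ls)}-N|\leq\jb{z'}-1$, we then have
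\begin{equation}\label{eq:lsize}
\tfrac38N\leq|l|s\leq\tfrac54N,\qquad\text{and hence}\qquad|S|\ls\omega(s).
\end{equation}

\noindent\textbf{(Case 2. $\sqrt N/4\leq\jb{z'}<N/4$)}
By \eqref{eq:Vsharp} and Lemma \ref{lem:weight} $(ii)$, $|\wh V(s,l)|\ls\delta N^{-\sigma}\jb{z'}^2E(s,N)$. Moreover,
$$b(s,z')\leq2\jb{z'}^{-\sigma}\big(\jb{z'}+|k'|s\big)\ls\jb{z'}^{-\sigma}NP(s)\ls\jb{z'}^{2-\sigma}P(s).$$
Hence $G\ls\delta^2\omega(s)b(s,z)\jb{\eta-ls}^{4-\sigma}$, and we conclude as in Case 1.

\smallskip
\noindent\textbf{(Case 3. $\jb{z'}<\sqrt N/4$)}
This is the echo region. Let $\Gamma_s$ be the set of such $l$, and let $M(s)=\int_{\Gamma_s}|\phi(s,z')|\,dl$. By \eqref{eq:Vsharp}, \eqref{eq:lsize} and the second part of Lemma \ref{lem:weight} $(ii)$,
\begin{equation}\label{eq:echo}
\int_{\Gamma_s}G\,dl\ls\delta N^{-\sigma}\omega(s)E(s,N)M(s).
\end{equation}
We divide $[1,t]$ into intervals $I=[\tau,\tau']$ with $\tau=2^j$ and $\tau'=\min(2\tau,t)$. For $s\in I$ and $l\in\Gamma_s$, we have $|k'|\leq K:=|k|+2N/\tau$. Let $\kappa$, $\Lambda$ and $\phi^*$ be as in Proposition \ref{prop:wave}.

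Since $\int_\R(\Lambda+(\eta-ls)^2/\Lambda)^{-1}dl=\pi/s$, the Cauchy--Schwarz inequality gives
$$M(s)^2\leq\frac\pi\tau\int_{\Gamma_s}\Big(\Lambda+\frac{\eta'^2}\Lambda\Big)\phi^*(z')^2\,dl.$$
The map $(s,l)\mapsto z'$ is injective for $l\neq0$, and its Jacobian is $|l|\sim N/\tau$. So the time integral becomes a frequency integral, as in the proof of velocity averaging lemmas, and Proposition \ref{prop:wave} yields
$$\int_IM(s)^2ds\ls\frac{\delta^2\kappa(1+\kappa\log\tau)}N.$$
Put $\ell=N/\tau$. Then $\kappa\leq2P(\tau)\min(\ell,1)$, and
$$\min(\ell,\ell^{-1})\log\tau\leq\min(\ell,\ell^{-1})\big(\log N+|\log\ell|\big)\leq\mu(\tau,N)+1.$$
It follows that
\begin{equation}\label{eq:M2}
\int_IM(s)^2ds\ls\frac{\delta^2}\tau\Big(\frac\kappa\ell+\frac{\kappa^2}\ell\log\tau\Big)\ls\delta^2P(\tau)^2\,\frac{1+\mu(\tau,N)}\tau.
\end{equation}

On $I$ we have $\mu(s,N)\geq\frac12\mu(\tau,N)$, so $\pl_s(E^2)\geq\frac{\mu(\tau,N)}{8\tau}E^2$. Combining this with the trivial bound $\int_IE^2ds\leq\tau E(\tau',N)^2$, we get
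\begin{equation}\label{eq:E2}
\int_IE(s,N)^2ds\ls\frac\tau{1+\mu(\tau,N)}E(\tau',N)^2.
\end{equation}
By \eqref{eq:echo}, \eqref{eq:M2}, \eqref{eq:E2} and the Cauchy--Schwarz inequality,
$$\int_I\int_{\Gamma_s}G\,dlds\ls\delta^2\omega(\tau)\,b(\tau',z).$$
For the last interval, this is at most $\delta^2b(t,z)$. For the others $\tau'=2\tau$, and Lemma \ref{lem:weight} $(iv)$ gives $\log b(2\tau,z)-\log b(\tau,z)\gtrsim\omega(\tau)$. As $\omega\leq1$, we deduce
$$\omega(\tau)\,b(2\tau,z)\ls b(2\tau,z)-b(\tau,z).$$
The sum over $\tau$ telescopes, and the proof is complete.
\end{proof}

\subsection{Bootstrap argument}
On the maximal interval of existence, let
$$\delta(T)=\sup_{1\leq t\leq T}\sup_z\frac{|\phi(t,z)|}{b(t,z)}.$$
Since $\mu(s,N)\leq2+\log s$, the function $\log(\jb z^\sigma b)$ is non-negative, bounded and Lipschitz in $t$ on bounded time intervals, uniformly in $z$. Hence $\delta(T)$ is continuous, $\delta(1)\leq2^\sigma\ep$, and the solution continues as long as $\delta(T)$ is bounded.

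Suppose that $\delta=\delta(T)$ is small. By Proposition \ref{prop:nonlinear}, the function $\psi=\phi_\ini+\int_1^tB\phi\,ds$ in \eqref{eq:Volterra} satisfies $|\psi|\ls(\ep+\delta^2)b$. By Lemma \ref{lem:resolvent} and Lemma \ref{lem:weight} $(iii)$,
$$|\wh\rho(t,k)|\ls(\ep+\delta^2)\,b(t,k,kt).$$
Using Lemma \ref{lem:weight} $(iii)$ once more, we get
$$\int_1^t|F(s,z)|\,ds\ls(\ep+\delta^2)\,b(t,z)\int_1^t|k|\jb{\eta-ks}^{\sigma+4}|\wh g(\eta-ks)|\,ds\ls(\ep+\delta^2)\,b(t,z).$$
Since $\phi=\psi+\int_1^tF\,ds$, we conclude that $\delta(T)\leq C(\ep+\delta(T)^2)$, with $C$ independent of $T$. If $\ep_0$ is small, continuity gives $\delta(T)\ls\ep$ for all $T$. Thus the solution is global, and \eqref{eq:decayA} follows from $b(t,k,kt)\leq4\jb{kt}^{1-\sigma}$. \qed

\section{Uniform bounds and semi-classical limit: Proof of Theorem \ref{thm:B}}\label{sec:B}

In this section we use only $|S(a)|\leq|a|$, so all constants are independent of $\hbar\in[0,1]$. Following \cite{MV,GNR}, we let the radius of analyticity decrease in time. Fix $0<\lambda\leq\frac14\min(\lambda_0,\lambda_1)$, with $\lambda_1$ from Lemma \ref{lem:resolvent}, and set
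$$e_\lambda(t,\zeta):=\jb\zeta^{-4}\exp\big(-\lambda(1+t^{-1/3})|\zeta|\big).$$
For $1\leq s\leq t$, we have
\begin{equation}\label{eq:temperate}
e_\lambda(s,\zeta')\leq\jb{\zeta-\zeta'}^4e^{2\lambda|\zeta-\zeta'|}\,e_\lambda(t,\zeta).
\end{equation}
Let $\CX_\lambda$ be the Banach space of continuous functions $r$ on $[1,\infty)\times\R$ such that $r(t,-k)=\overline{r(t,k)}$ and
$$\|r\|_{\CX_\lambda}:=\sup_{t,k}\frac{|r(t,k)|}{e_\lambda(t,kt)}<\infty.$$
By Lemma \ref{lem:resolvent} and \eqref{eq:temperate}, $(1+\CL)^{-1}$ is bounded on $\CX_\lambda$.

\subsection{Expansion of the wave operator}
Given $r\in\CX_\lambda$, let $\wh V=\wh w\,r$, and let $\phi$ be the solution \eqref{eq:Duhamel} of the linear equation \eqref{eq:profile}. Put $\phi_0(t)=\phi_\ini+\int_1^tF\,ds$. We have $|\phi_\ini(z)|\leq\ep e^{-\lambda_0|\eta|}$. Estimating $F$ by \eqref{eq:temperate} and integrating in the variable $\eta-ks$, we get
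\begin{equation}\label{eq:phi0}
|\phi_0(t,k,\eta)|\ls(\ep+\|r\|_{\CX_\lambda})\,e_\lambda(t,\eta).
\end{equation}
The iterates $\phi_n(t)=\int_1^tB(s)\phi_{n-1}(s)\,ds$ are given by
\begin{equation}\label{eq:Dyson}
\phi_n(t,k,\eta)=\Big(\frac{-1}{2\pi}\Big)^n\int_{1<s_1<\dots<s_n<t}\int_{\R^n}\phi_0\Big(s_1,k-\sum_{j=1}^nl_j,\zeta_0\Big)\prod_{j=1}^nS(l_jy_j)\wh V(s_j,l_j)\,dl\,ds,
\end{equation}
where
$$\zeta_j=l_js_j,\qquad\zeta_0=\eta-\sum_{j=1}^n\zeta_j,\qquad y_j=\eta-ks_j-\sum_{i>j}l_i(s_i-s_j).$$

\begin{lemma}[Convergence of the expansion]\label{lem:Dyson}
If $\|r\|_{\CX_\lambda}$ is small, then $\phi=\sum_{n\geq0}\phi_n$ and $\phi$ is continuous. On each set $\{|\eta|+|k|t\leq A\}$, the integrands in \eqref{eq:Dyson} have majorants which are independent of $(t,k,\eta)$, and whose integrals over $1<s_1<\dots<s_n<\infty$ and $l\in\R^n$ are summable in $n$.
\end{lemma}

\begin{proof}
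On this set, $|y_j|\leq A+\sum_{i=1}^n|\zeta_i|$. Since $x^n\leq n!\lambda^{-n}e^{\lambda x}$ for $x\geq0$,
$$\prod_{j=1}^n|S(l_jy_j)\wh V(s_j,l_j)|\leq n!\,\lambda^{-n}e^{\lambda A}\prod_{j=1}^n|l_j|e^{\lambda|l_js_j|}|\wh V(s_j,l_j)|.$$
Each $l_j$-integral is $O(\|r\|_{\CX_\lambda}s_j^{-2})$, and the ordered time integral of $\prod s_j^{-2}$ equals $1/n!$. So the right side has integral at most $e^{\lambda A}(C\|r\|_{\CX_\lambda})^n$. As $\phi_0$ is bounded and continuous, this gives the majorants and the continuity of the sum.

The remainder $\phi-\sum_{j<n}\phi_j$ is given by \eqref{eq:Dyson} with $\phi$ in place of $\phi_0$. By Minkowski's inequality, its $L^2$ norm on $\{|\eta|+|k|t\leq A\}$ is at most $e^{\lambda A}(C\|r\|_{\CX_\lambda})^n\sup_s\|\phi(s)\|_{L^2}$. This tends to zero, by \eqref{eq:Duhamel} and \eqref{eq:source}.
\end{proof}

On the line $\eta=kt$, which determines the density, the expansion satisfies a much better bound.

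\begin{proposition}[Multilinear estimate]\label{prop:multi}
For $n\geq1$ and $\eta=kt$,
\begin{equation}\label{eq:multi}
\int_{1<s_1<\dots<s_n<t}\int_{\R^n}e_\lambda(s_1,\zeta_0)\prod_{j=1}^n|l_jy_j|\,e_\lambda(s_j,\zeta_j)\,dl\,ds\leq C^ne_\lambda(t,kt),
\end{equation}
where $C$ depends only on $\lambda$.
\end{proposition}

\begin{proof}
Substituting $k=t^{-1}\sum_{i=0}^n\zeta_i$ in the definition of $y_j$, we obtain
\begin{equation}\label{eq:Green}
y_j=\Big(1-\frac{s_j}t\Big)\sum_{i=0}^j\zeta_i+\sum_{i>j}\frac{s_j}{s_i}\Big(1-\frac{s_i}t\Big)\zeta_i.
\end{equation}
Put $s_0=s_1$, $\theta(s)=s^{-1/3}(1-s/t)$ and $D=\sum_{i=0}^n\theta(s_i)|\zeta_i|$. Since $\min(1,s_j/s_i)\leq(s_j/s_i)^{1/3}$, the identity \eqref{eq:Green} gives the two bounds
\begin{equation}\label{eq:ybounds}
|y_j|\leq s_j^{1/3}D,\qquad|y_j|\leq\Big(1-\frac{s_j}t\Big)\sum_{i=0}^n|\zeta_i|.
\end{equation}
By concavity, $s^{-1/3}-t^{-1/3}\geq\theta(s)/3$. Hence the product of the exponentials in \eqref{eq:multi} is at most $\exp(-\lambda(1+t^{-1/3})|kt|)\,e^{-2\nu D}$, where $\nu=\lambda/6$. Changing variables from $l_j$ to $\zeta_j$, we are reduced to showing that
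\begin{equation}\label{eq:reduced}
\int_{\R^n}\int_{1<s_1<\dots<s_n<t}\frac{e^{-2\nu D}}{\jb{\zeta_0}^4}\prod_{j=1}^n\frac{|y_j||\zeta_j|}{s_j^2\jb{\zeta_j}^4}\,ds\,d\zeta_1\cdots d\zeta_n\leq\frac{C^n}{\jb{kt}^4}.
\end{equation}
We split the integral according to the index $m\in\{0,\dots,n\}$ for which $|\zeta_m|$ is largest. Then $\jb{\zeta_m}^{-4}\leq(n+1)^4\jb{kt}^{-4}$, and we take $(\zeta_i)_{i\neq m}$ as the variables of integration.

If $m=0$, the first bound in \eqref{eq:ybounds} gives $e^{-\nu D}\prod|y_j|\leq n!\,\nu^{-n}\prod s_j^{1/3}$. The ordered time integral of $\prod s_j^{-5/3}$ is at most $C^n/n!$, and each $\zeta_j$-integral converges. So this part satisfies \eqref{eq:reduced}.

If $m\geq1$, we use the first bound in \eqref{eq:ybounds} for $j\neq m$ and the second for $j=m$:
$$e^{-2\nu D}|\zeta_m|\prod_{j=1}^n|y_j|\leq\frac{(n-1)!}{\nu^{n-1}}\prod_{\substack{1\leq j\leq n\\ j\neq m}}s_j^{1/3}\cdot(n+1)\Big(1-\frac{s_m}t\Big)\zeta_m^2\,e^{-\nu\theta(s_m)|\zeta_m|}.$$
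We let $s_m$ range over all of $[1,t]$, and keep the other $n-1$ times ordered. Their integral is at most $C^{n-1}/(n-1)!$. It remains to check that
\begin{equation}\label{eq:lasttime}
\sup_{t\geq1,\ \zeta\in\R}\int_1^t\Big(1-\frac st\Big)\frac{\zeta^2}{s^2}\,e^{-\nu\theta(s)|\zeta|}\,ds<\infty.
\end{equation}
For $s\leq t/2$, the integrand is $O(s^{-2}\theta(s)^{-2})=O(s^{-4/3})$. For $s\geq t/2$, we set $u=1-s/t$ and bound the integral by
$$\frac4t\int_0^\infty\zeta^2u\,e^{-\nu t^{-1/3}|\zeta|u}\,du\ls t^{-1/3}.$$
This proves \eqref{eq:lasttime}. The integrals in $\zeta_i$, $i\neq m$, converge, and \eqref{eq:reduced} follows by summing over $m$.
\end{proof}

\subsection{Construction of the solution: Proof of Theorem \ref{thm:B} $(i)$}
Let $r_\ini(t,k)=\phi_\ini(k,kt)$ and $\CN(r)(t,k)=\sum_{n\geq1}\phi_n(t,k,kt)$. By Lemma \ref{lem:Dyson}, the self-consistency condition $r(t,k)=\phi(t,k,kt)$ is equivalent to
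\begin{equation}\label{eq:fixed}
(1+\CL)r=r_\ini+\CN(r).
\end{equation}
Clearly $\|r_\ini\|_{\CX_\lambda}\ls\ep$ and $\CN(0)=0$. Each $\phi_n$ is the sum of an $n$-linear and an $(n+1)$-linear expression in $r$. Hence \eqref{eq:phi0} and Proposition \ref{prop:multi} give, for small $r$ and $r'$,
\begin{equation}\label{eq:Lip}
\|\CN(r)-\CN(r')\|_{\CX_\lambda}\ls\big(\ep+\|r\|_{\CX_\lambda}+\|r'\|_{\CX_\lambda}\big)\|r-r'\|_{\CX_\lambda}.
\end{equation}
For small $\ep_0$, the contraction principle yields a unique solution of \eqref{eq:fixed} in a ball of $\CX_\lambda$ of radius $C\ep$. The corresponding $\phi$ solves \eqref{eq:profile}--\eqref{eq:self} with $\wh\rho=r$.

For $\hbar=0$, the potential is smooth in $x$, and $g+f$ is constant along the characteristics. Velocities change by $O(\ep)$ along them. So $f$ is a classical solution of the transport equation, and it decays rapidly in $v$, uniformly in $x$. Let $\chi(0)=1$ with $\wh\chi\in C_c^\infty$. As $R\to\infty$, the function $\int f\chi(v/R)dv$ converges uniformly to $\int f\,dv$. Its Fourier transform converges locally uniformly to $\wh f(t,k,0)=r(t,k)$, because $\wh f$ is continuous. Thus $\rho=\int f\,dv$. \qed

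\subsection{Semi-classical limit: Proof of Theorem \ref{thm:B} $(ii)$}
We indicate the dependence on $\hbar$ by a superscript. By \eqref{eq:fixed},
\begin{equation}\label{eq:diff}
(1+\CL^\hbar)(r^\hbar-r^0)=\big(\CN^\hbar(r^\hbar)-\CN^\hbar(r^0)\big)+(\CN^\hbar-\CN^0)(r^0)-(\CL^\hbar-\CL^0)r^0.
\end{equation}
All the estimates above also hold with $\lambda/2$ in place of $\lambda$, and we measure \eqref{eq:diff} in $\CX_{\lambda/2}$. By \eqref{eq:Lip}, the first term on the right can be absorbed. For the other two, we fix $r=r^0$ and use
$$|S^\hbar(a)-a|\leq\hbar^2|a|^3,\qquad e_\lambda(s,\zeta)\leq e^{-\lambda|\zeta|/2}e_{\lambda/2}(s,\zeta).$$

Compared with the proof of \eqref{eq:phi0}, the bound for $F^\hbar-F^0$ has the extra factor $\hbar^2|ks|^2|\eta-ks|^2$. Its polynomial part is absorbed by $e^{-\lambda|ks|/2}$ and by the decay of $\wh g$. So $|\phi_0^\hbar-\phi_0^0|\ls\ep\hbar^2e_{\lambda/2}(t,\eta)$. At $\eta=kt$, this bounds $(\CL^\hbar-\CL^0)r^0$.

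Next, we write $\phi_n^\hbar-\phi_n^0$ as a sum of $n+1$ terms, in each of which one factor of \eqref{eq:Dyson} is replaced by a difference. If that factor is $\phi_0$, we use the bound just obtained. If it is $S(l_jy_j)$, we get the extra factor $\hbar^2|l_jy_j|^2\leq\hbar^2(\sum_{i=0}^n|\zeta_i|)^4$, by \eqref{eq:ybounds}. Its polynomial part is absorbed by $\prod_{i=0}^ne^{-\lambda|\zeta_i|/2}$. Proposition \ref{prop:multi} then gives $\|(\CN^\hbar-\CN^0)(r^0)\|_{\CX_{\lambda/2}}\ls\ep^2\hbar^2$. Hence $\|r^\hbar-r^0\|_{\CX_{\lambda/2}}\ls\ep\hbar^2$, and the theorem holds with $c=\lambda/2$. \qed

\section{Long-time asymptotics: Proof of Corollary \ref{cor:C}}\label{sec:C}

In both theorems we have $|\wh\rho(t,k)|+|\wh V(t,k)|\ls\jb{kt}^{-5}$. Consequently,
\begin{equation}\label{eq:Vdecay}
\|\pl_x^jV(t)\|_{L^\infty}\ls t^{-1-j},\qquad\|\pl_v^j\Theta(t)\|_{L^\infty}\ls\log t,\qquad0\leq j\leq3.
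\end{equation}

\subsection{Profile of the density: Proof of $(i)$}
Let $h(t,\eta)=\psi(t,\eta/t,\eta)$, with $\psi$ as in \eqref{eq:Volterra}. This function is bounded. We claim that it has a pointwise limit $h_\infty(\eta)$ as $t\to\infty$, and that $h_\infty(\eta)\to\wh f_\ini(0,0)$ as $\eta\to0$.

In the setting of Theorem \ref{thm:A},
$$h(t,\eta)=\phi_\ini\Big(\frac\eta t,\eta\Big)-\frac1{2\pi}\int_1^t\!\!\int_\R S\Big(l\eta\Big(1-\frac st\Big)\Big)\wh V(s,l)\,\phi\Big(s,\frac\eta t-l,\eta-ls\Big)\,dlds.$$
By \eqref{eq:rough}, the integrand is $O(|\eta|\jb\eta|l|\jb{ls}^{2-\sigma})$, which is integrable on $[1,\infty)\times\R$. So the claim follows by dominated convergence. In the setting of Theorem \ref{thm:B}, we apply dominated convergence to \eqref{eq:Dyson}, with the majorants of Lemma \ref{lem:Dyson}. In the limit $t\to\infty$ we have $y_n=\eta$, so the sum over $n\geq1$ tends to zero as $\eta\to0$.

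For $\eta\neq0$, put $q_u=1-u/|\eta|$. By \eqref{eq:Volterra} and \eqref{eq:resolvent},
$$\wh\rho\Big(t,\frac\eta t\Big)=h(t,\eta)-\int_0^{|\eta|(1-1/t)}\CR_{\eta/t}(u)\,h(q_ut,q_u\eta)\,du.$$
By the claim and the last part of Lemma \ref{lem:resolvent}, this converges to a limit $\wh a(\eta)$, and $\wh a(\eta)\to\wh f_\ini(0,0)$ as $\eta\to0$. Since $|\wh\rho(t,\eta/t)|\ls\jb\eta^{-5}$, the convergence also holds in $L^1_\eta$. By Fourier inversion, $t\rho(t,tv)\to a(v)$ and $tV(t,tv)\to\wh w(0)a(v)$ uniformly. Integrating the latter against $dt/t$ gives the statement on $\Theta$. \qed

\subsection{Modified scattering: Proof of $(ii)$ and $(iii)$}
By \eqref{eq:source}, the expression in braces in \eqref{eq:Duhamel} converges in $L^2$. It therefore suffices to prove that the modified wave operators converge strongly. We use Cook's method, as in linear long-range scattering \cite{DG}.

Let $\hbar>0$, $\varphi\in\mathcal S(\R)$ and $u(t)=\CU_V(t,1)\varphi$. Commuting $\J_t$ with the equation gives the identity used in \cite{HH},
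$$\J_tu(t)=\CU_V(t,1)\J_1\varphi+\int_1^t\CU_V(t,s)\,s\,\pl_xV(s)\,u(s)\,ds.$$
By \eqref{eq:Vdecay}, $\|\J_tu(t)\|_{L^2}\ls1+\log t$. The Weyl relation $e^{ilx}=e^{-i\hbar tl^2/2}e^{iltp}e^{il\J_t}$ then yields
$$\big\|\big(V(t,x)-V(t,tp)\big)u\big\|_{L^2}\leq\int_\R|\wh V(t,l)|\big(|l|\,\|\J_tu\|_{L^2}+tl^2\|u\|_{L^2}\big)dl\ls\frac{1+\log t}{t^2}.$$
The left side equals $\hbar\|\pl_t\Omega(t)\varphi\|_{L^2}$, where $\Omega(t)=e^{i\Theta(t,p)/\hbar}\CU(t)^*\CU_V(t,1)$. Thus the unitary operators $\Omega(t)$ converge strongly. By approximation with finite-rank operators, $\Omega(t)A\Omega(t)^*$ converges in $\mathfrak S^2$ for each $A\in\mathfrak S^2$. The operator in $(ii)$ is $\Omega(t)A(t)\Omega(t)^*$, where $A(t)=\CU_V(1,t)Q(t)\CU_V(t,1)$ converges in $\mathfrak S^2$ by \eqref{eq:Duhamel} and \eqref{eq:source}. This proves $(ii)$.

Let $\hbar=0$. We write the position as $X=x+tv+\pl_v\Theta(t,v)$, which is an area-preserving change of variables. In the coordinates $(x,v)$, the characteristics solve
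$$\dot x=t\big(\pl_xV(t,X)-\pl_xV(t,tv)\big)+\pl_v^2\Theta(t,v)\,\pl_xV(t,X),\qquad\dot v=-\pl_xV(t,X).$$
By \eqref{eq:Vdecay}, this vector field and its gradient in $(x,v)$ are $O(t^{-2}(\jb x+\log t))$. So a function transported by it, with data in $C_c^\infty$, has bounded support and bounded gradient for all times. Its time derivative is $O(t^{-2}(1+\log t))$ in $L^2$. By density, the associated unitary propagator converges strongly on $L^2(\R^2)$. Together with \eqref{eq:Duhamel}, this proves $(iii)$. \qed

\end{document}
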